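\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\begin{document}
\title[Non-minimal Yang-Mills connections]{Non-minimal Yang-Mills connections for every metric near the round four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Riemannian metric on $S^4$ whose conformal class is $C^0$-close to the round one admits an irreducible Yang-Mills connection on the trivial $SO(3)$-bundle, or equivalently on the trivial $SU(2)$-bundle. Such a connection is neither selfdual nor anti-selfdual. The metric is not assumed to be symmetric or generic. The proof combines direct minimizing among connections invariant under a finite $2$-group, Smith theory, and a cup product argument over the conformal group.
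\end{abstract}
\maketitle

\section{Introduction}

Let $E$ be an $SO(3)$-bundle over a closed oriented Riemannian $4$-manifold $(M,g)$. For a connection $D$ on $E$ set
\[
\E_g(D)=\frac1{16\pi^2}\int_M|F_D|^2\,dV_g=e^+(D)+e^-(D),
\]
where $e^\pm$ are the contributions of $F_D^\pm$. The norm is chosen so that the standard instanton has energy one, and then $e^+-e^-=p_1(E)/4$. The functional depends only on the conformal class of $g$. Its critical points are the Yang-Mills connections. Selfdual (SD) and anti-selfdual (ASD) connections are absolute minimizers.

Sedlacek \cite{Sed} found Yang-Mills connections by minimizing with $w_2(E)$ fixed. Yin \cite{Yin} proved a strict inequality for the cost of attaching a bubble, and deduced that a minimizer exists on every bundle with $|p_1|\le3$. On the trivial bundle these methods give only flat connections. Taubes \cite{Tau} developed a Morse theory aimed at the higher critical points, but bubbling makes it hard to extract solutions from it on a given manifold.

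On the round $S^4$, non-minimal solutions were found by Sibner, Sibner and Uhlenbeck \cite{SSU}, Sadun and Segert \cite{SS} and Bor \cite{Bor}. For certain other metrics and manifolds they were found by Parker \cite{Par}, Wang \cite{Wang} and Gritsch \cite{Gri}. All these constructions assume that the metric has a continuous group of isometries. One would like to know whether non-minimal solutions exist for every metric.

We answer this question in a full neighborhood of the round metric $g_0$. For a metric $g$ on $S^4$, let $\hat g$ be the conformal metric with the volume form of $g_0$, and put $\delta(g)=\sup|\hat g-g_0|_{g_0}$.

\begin{thm}\label{thm:main}
There is $c\in(2,4)$ with the following property. For every $\varepsilon>0$ there is $\delta>0$ such that every smooth metric $g$ on $S^4$ with $\delta(g)\le\delta$ admits a smooth Yang-Mills connection $D$ on the trivial $SO(3)$-bundle, with holonomy $SO(3)$ and $|\E_g(D)-c|<\varepsilon$.
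\end{thm}

Since $p_1=0$, a connection of positive energy on this bundle is neither SD nor ASD, and it is not a minimizer. It lifts to the trivial $SU(2)$-bundle. No derivative of $g$ enters the hypothesis.

\begin{cor}\label{cor:pinch}
There is $\kappa<1$ such that every closed simply connected Riemannian $4$-manifold with sectional curvature in $[\kappa,1]$ carries an irreducible Yang-Mills connection that is neither SD nor ASD.
\end{cor}

\begin{rem}
The question for arbitrary metrics is not settled here. Our constant $\delta$ is not explicit, and the argument gives one solution.
\end{rem}

Two things prevent a direct use of the implicit function theorem. First, we do not know that the solutions on the round sphere are nondegenerate, and a degenerate critical point may disappear under perturbation. Second, they come in noncompact families under the conformal group, so a perturbed solution may escape by bubbling.

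To describe how these are handled, let $\B$ be the space of $W^{1,5}$ connections on $E\to S^4$ with trivial stabilizer, modulo gauge. A subgroup $\Gamma\subset SO(5)$ acts on $\B$ by pullback, and we write $\B^\Gamma$ for the fixed set. Put $\E=\E_{g_0}$ and
\[
d\mu_D=\frac{1}{16\pi^2}|F_D|^2_{g_0}\,dV_{g_0},\qquad b(D)=\int_{S^4}x\,d\mu_D\in\R^5 .
\]
For $c>0$, let $K_c\subset\B$ be the set of $g_0$-Yang-Mills connections with $\E=c$ and $b=0$.

\begin{thm}\label{thm:min}
Let $E$ be trivial. There are a group $\Gamma\subset SO(5)$ of order $128$, a number $c\in(2,4)$, and a nonempty open and closed subset $K_*$ of $K_c^\Gamma$ whose points are local minimizers of $\E$ on $\B^\Gamma$.
\end{thm}

\begin{thm}\label{thm:tech}
Let $E$ be an $SO(3)$-bundle over $S^4$ and $\Gamma\subset SO(5)$ a finite $2$-group. Suppose that $c>0$ is an isolated critical value of $\E$ on $E$, and that $K_c$ is compact in the smooth topology. Suppose also that $K_c^\Gamma$ has a nonempty open and closed subset $K_*$ consisting of local minimizers of $\E$ on $\B^\Gamma$. Then for every $\varepsilon>0$, every smooth metric $g$ with $\delta(g)$ sufficiently small admits a smooth Yang-Mills connection on $E$ with holonomy $SO(3)$ and energy within $\varepsilon$ of $c$.
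\end{thm}

In Theorem \ref{thm:tech} the metric $g$ is not required to be $\Gamma$-invariant. By Smith theory, a symmetric minimum forces the critical set to have nonzero local cohomology, however degenerate it may be. This cohomology survives when the symmetry is broken. Its product with the top class of the ball of conformal dilations cannot be carried by the boundary of that ball, and this produces a solution that has not bubbled.

Theorem \ref{thm:min} is proved by a strict inequality in the spirit of \cite{Yin}. The test connection is modelled on the monopole--antimonopole configuration of \cite{SSU}. We do not claim that the minimizer is a new solution on the round sphere; what matters is that it minimizes in a class defined by a finite $2$-group. The gap and discreteness theorems of Gursky, Kelleher and Streets \cite{GKS} and of Waldron and Yin \cite{WY} are essential inputs. Perturbing along a noncompact conformal orbit follows Ambrosetti and Malchiodi \cite{AM}, who treated the Yamabe problem, where the orbit is nondegenerate. The balancing condition $b=0$ goes back to Hersch \cite{Her}, and the isolating blocks to Gromoll and Meyer \cite{GM} and Conley \cite{Con}. Smith theory has been applied to local homology before, for instance in Hamiltonian dynamics \cite{CG}.

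Section \ref{sec:pre} collects known results. Section \ref{sec:test} constructs the test connection and proves Theorem \ref{thm:min}. Section \ref{sec:red} reduces the perturbed problem to finite dimensions, and Section \ref{sec:proof} proves the remaining statements.

\section{Preliminaries}\label{sec:pre}

\subsection{Yang-Mills connections on the round sphere}
A finite energy Yang-Mills connection on $\R^4$ extends to $S^4$ \cite{Uhl}. We use the following facts about Yang-Mills connections on $SO(3)$-bundles over $(S^4,g_0)$.

\begin{enumerate}
\item[(Y1)] A nonflat one has holonomy $SO(3)$, since a harmonic $2$-form on $S^4$ vanishes. If it is SD or ASD, its energy is a positive integer. If that integer is $1$, it is a conformal image of the standard instanton \cite{AHS}, so its curvature at each point is an isomorphism from $\Lambda^+$ or $\Lambda^-$ to the fiber of $\mathfrak{so}(E)\cong E$.
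\item[(Y2)] If it is neither SD nor ASD, then $e^+>1$ and $e^->1$. The weak inequalities are proved in \cite{GKS}, and the strict ones in \cite[Corollary 1.3]{WY}.
\item[(Y3)] On the trivial bundle, every critical value of $\E$ below $4$ is isolated \cite[Corollary 1.4]{WY}.
\item[(Y4)] A sequence of bounded energy has a subsequence converging to a bubble tree. This consists of a weak limit and finitely many nonflat bubbles, all of them Yang-Mills connections on $S^4$. The limits of $e^+$ and $e^-$ are the sums of the corresponding energies of the pieces. If there is no bubble, the convergence is smooth modulo gauge. See \cite{Tau,WY}.
\end{enumerate}
In particular, every nonflat Yang-Mills connection satisfies
\begin{equation}\label{eq:one}
\max(e^+,e^-)\ge1 .
\end{equation}

\begin{lem}\label{lem:compact}
If $E$ is trivial and $2<c<4$, then $K_c$ is compact in the smooth topology.
\end{lem}

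\begin{proof}
Apply (Y4) to a sequence in $K_c$. The sums of $e^+$ and of $e^-$ over the pieces both equal $c/2\in(1,2)$. As this is not an integer, some piece is neither SD nor ASD. By (Y2) and \eqref{eq:one} it is the only nonflat piece. If it were a bubble, the measures $\mu_D$ would converge to a single point mass, contradicting $b=0$.
\end{proof}

\subsection{Yang-Mills flow}
The Yang-Mills flow on a closed $4$-manifold has a unique smooth solution for all time \cite{Str,Wal}. By uniqueness it preserves symmetries. Like the $\alpha$-flow in \cite{HTY,Yin}, it serves to improve a minimizing sequence.

\begin{lem}\label{lem:flow}
Let $D_i$ be smooth connections of bounded energy on a bundle over $S^4$, and let $D_i'$ be the result of the flow at time one. Suppose $\E(D_i)-\E(D_i')\to0$. Then the following hold along a subsequence.
\begin{enumerate}
\item[(F1)] $\mu_{D_i}$ and $\mu_{D_i'}$ have the same weak limit $\mu$.
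\item[(F2)] The set $\Sigma$ of atoms of $\mu$ is finite. On compact subsets of $S^4\setminus\Sigma$, $D_i'$ converges smoothly modulo gauge to a Yang-Mills connection $D_\infty$, which extends to $S^4$.
\item[(F3)] At each point of $\Sigma$, suitable rescalings of $D_i'$ converge smoothly modulo gauge on compact subsets of $\R^4$ to a nonflat Yang-Mills connection of finite energy.
\end{enumerate}
\end{lem}

This is the standard bubbling analysis of the flow \cite{Str,Sch,HTY}. Along the flow,
\[
\Big|\frac d{dt}\int\chi|F|^2\Big|\le C\int\big(|\chi|\,|D^*F|^2+|d\chi|\,|F|\,|D^*F|\big),
\]
and $\int_0^1\!\int|D^*F|^2\to0$. This gives (F1). It also shows, at every scale, that small energy on a ball at time one implies small energy on a backward parabolic cylinder. Thus $\varepsilon$-regularity applies at time one and gives (F2) and (F3).

\subsection{An instanton of charge two}\label{subsec:witten}
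Write $S^4=\{(z_1,z_2,t)\}\subset\mathbb C^2\times\R$, with poles $P_\pm=(0,0,\pm1)$. Let $\tau_j$ multiply $z_j$ by $e^{i\pi/4}$, and let $\sigma$ conjugate both $z_1$ and $z_2$. These maps generate a group $\Gamma\subset SO(5)$ of order $128$. The fixed set of $\tau_j$ is the sphere $S_j=\{z_j=0\}$. Every orbit other than the two poles has at least $8$ points. The conformal maps that are dilations in stereographic coordinates centered at $P_+$ commute with $\Gamma$; we call them \emph{polar dilations}.

Put $v=(z_2,t)\in\R^3$, $\zeta=z_1/(1+|v|)$ and $n=v/|v|$. The coordinates $(\zeta,n)$ identify the complement of the circle $\{v=0\}$ conformally with $H^2\times S^2$, where $H^2$ is the hyperbolic disc. Identify $\mathfrak{so}(3)$ with $(\R^3,\times)$, and let $i$ act on $n^\perp$ by $n\times\cdot$. Consider the connection form
\[
\alpha\,n+(\phi-1)(n\times dn),\qquad \phi=\frac{3\zeta^2}{h},\quad \alpha=i(\partial-\bar\partial)\log h,\quad h=1+|\zeta|^2+|\zeta|^4 .
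\]
Its curvature is
\begin{equation}\label{eq:wittenF}
-(1-|\phi|^2)(\mathrm{vol}_{H^2}+\mathrm{vol}_{S^2})\,n+(d\phi+i\alpha\phi)\wedge(n\times dn).
\end{equation}
This is Witten's solution \cite{Wit} for the Blaschke product $\zeta^3$. It extends to a smooth connection $I$ on $S^4$, which is selfdual for the product orientation and has $\E(I)=2$.

The formula shows that $I$ is preserved by the following lifts of the generators of $\Gamma$.
\begin{itemize}
\item $\tau_1$ lifts by a rotation through $\pi/2$ about the axis $n$.
\item $\tau_2$ lifts by the constant rotation through $\pi/4$ about $e_3=(0,0,1)$.
\item $\sigma$ acts on $v$ by a reflection $R$, and lifts by $-R$.
\end{itemize}
Since the lifts preserve $I$, they extend over the circle. Since $I$ has trivial stabilizer, they define an action of $\Gamma$. At $P_+$ we have $\phi=d\phi=0$. So by \eqref{eq:wittenF}, $F_I(P_+)$ is nonzero and takes values in $\R e_3$.

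\subsection{Smith theory}
Cohomology means \v Cech cohomology with coefficients in $\Z_2$. Let a finite $2$-group $\Gamma$ act linearly on $\R^m$, and let $N^-\subset N$ be compact invariant subsets. Smith's theorem \cite[Chapter III, \S7]{Bre} states that
\begin{equation}\label{eq:smith}
H^*(N,N^-)=0\quad\Longrightarrow\quad H^*\big(N^\Gamma,(N^-)^\Gamma\big)=0 .
\end{equation}

\section{Construction of a symmetric minimizer}\label{sec:test}

In this section $\Gamma$ is the group of Section \ref{subsec:witten}.

\subsection{Preparation}
Call a $\Gamma$-equivariant $SO(3)$-bundle $E$ \emph{admissible} if $\tau_1$ acts on the fibers over $S_1$ by rotations through $\pi/2$, and $\tau_2$ acts on the fibers over $S_2$ by rotations through $\pi/4$. Let $\nu_j$ be the unit section of $E|_{S_j}$ about which $\tau_j$ rotates positively. The two rotations commute at the poles, so $\nu_1=\pm\nu_2$ there.

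The lune $Q=\{z_1,z_2\in[0,\infty)\}\subset S^4$ is a disc fixed by $\sigma$. Its edges are $Q\cap S_1$ and $Q\cap S_2$, and its corners are the poles. Since $\sigma\tau_j\sigma=\tau_j^{-1}$, we have $\sigma\nu_j=-\nu_j$ on the edges. Hence $\sigma$ acts on $E|_Q$ by rotations through $\pi$. Its $(-1)$-eigenbundle $V$ has rank two, and the lines $\R\nu_j$ form a line subbundle $\ell$ of $V|_{\partial Q}$. In a trivialization of $V$ over $Q$, the line $\ell$ turns through an angle $\pi\,w(E)$ around $\partial Q$. The integer $w(E)$ is defined up to sign.

For a $\Gamma$-invariant connection $D$, the subbundle $V$ is parallel over $Q$, and $\ell$ is parallel along each edge. By Stokes' theorem the curvature of $V$ has integral $\pm\pi\,w(E)$ over $Q$. Therefore
\begin{equation}\label{eq:wind}
|w(E)|\le C\sup|F_D|
\end{equation}
with a universal constant $C$.

The bundle $E_I$ of $I$ is admissible. On it $\nu_1=\pm n$ with a fixed sign, while $\nu_2=e_3$ at both poles. So $\nu_1=\nu_2$ at one pole and $\nu_1=-\nu_2$ at the other. Thus $\ell$ is not orientable, and $w(E_I)$ is odd.

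Let $\mathcal S$ be the set of smooth $\Gamma$-invariant connections on admissible bundles with $p_1=0$ and $w\ne0$. It is preserved by the Yang-Mills flow and by polar dilations.

\subsection{Gluing}
\begin{lem}\label{lem:test}
The set $\mathcal S$ contains a connection of energy less than $4$.
\end{lem}

\begin{proof}
Use stereographic coordinates $\xi$ centered at $P_+$, and write $I=d+A$ in the radial gauge. In this gauge $\Gamma$ acts on the fibers by constant matrices, and $V$ and $\ell=\R e_3$ are constant. Split $A=A^\ell+A^\perp$ according to $\R^3=\ell\oplus\ell^\perp$. Both parts are invariant and have no radial component. Since $F_I(P_+)$ takes values in $\ell$,
\[
|A^\perp|\le C|\xi|^2,\qquad|\nabla A^\perp|\le C|\xi| .
\]
For small $r$ let $A_r=A^\ell+\chi(|\xi|/r)A^\perp$, where $\chi=0$ on $[0,5/4]$ and $\chi=1$ on $[2,\infty)$. This changes the curvature by $O(r)$ on $\{r\le|\xi|\le2r\}$. Since $F_I(P_+)\neq0$, the energy of $A_r$ on $\{|\xi|\ge r\}$ is at most
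\[
2-c_0r^4+Cr^5<2,
\]
where $c_0>0$ and $r$ is small.

Transplant the bundle and the connection from $\{|\xi|\ge r\}$ to $\{|\xi|\le r\}$ by the inversion $\xi\mapsto r^2\xi/|\xi|^2$. The inversion is conformal, reverses orientation and commutes with $\Gamma$. Glue the two halves along $|\xi|=r$ by the constant rotation $T$ through $\pi$ about $\ell$. This rotation commutes with the action of $\Gamma$ on the fibers and fixes $A^\ell$. We obtain an invariant Lipschitz connection of energy less than $4$ on an admissible bundle $E$. The Chern--Weil integrals of the two halves cancel, so $p_1(E)=0$.

It remains to compute $w(E)$. Extend $\ell$ as a constant line across the arc $Q\cap\{|\xi|=r\}$. Its turning number around $Q\cap\{|\xi|\ge r\}$ is then $w(E_I)$. The inversion reverses the orientation of $Q$. The map $T|_V$ is the reflection in $\ell$, so it reverses the orientation of $V$. The contributions of the two halves therefore add, and $w(E)=\pm2w(E_I)\ne0$. Smoothing the connection and averaging over $\Gamma$ finishes the proof.
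\end{proof}

\subsection{Direct minimizing}
\begin{proof}[Proof of Theorem \ref{thm:min}]
Let $c=\inf_{\mathcal S}\E$, so that $c<4$. Lemma \ref{lem:flow} applies to every minimizing sequence in $\mathcal S$, since the flow preserves $\mathcal S$. If $c=0$, then $\Sigma$ is empty and $\sup|F_{D_i'}|\to0$, which contradicts \eqref{eq:wind}. So $c>0$.

Put $c_1=\frac12\min(c,1)$. Using polar dilations, choose a minimizing sequence $D_i$ with energy exactly $c_1$ on the hemisphere centered at $P_+$. The set $\Sigma$ is $\Gamma$-invariant, and each of its points carries energy at least $1$ by (F3) and \eqref{eq:one}. Hence $\Sigma$ has at most three points and consists of poles. By (F1) and $c_1<1$, we have $P_+\notin\Sigma$. So $D_\infty$ has energy $c_1$ on that hemisphere and is not flat.

We claim that $D_\infty$ is neither SD nor ASD. Since $p_1=0$, we have $e^\pm(D_i')\to c/2<2$. So if $D_\infty$ were SD or ASD, it would have energy $1$. The lifts of $\tau_1$ preserve connections that converge smoothly near $P_+$, so a subsequence of these lifts converges there. The limit preserves $D_\infty$ and rotates the fiber over $P_+$ through $\pi/2$. By (Y1), the curvature at $P_+$ identifies this rotation with the action of $\tau_1$ on $\Lambda^+$ or $\Lambda^-$. But that action is a rotation through $\pi/4$. This proves the claim.

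By (Y2), $e^\pm(D_\infty)>1$. A bubble would add at least $1$ to one of the limits of $e^\pm(D_i')$, which is impossible because $c/2<2$. Hence $\Sigma$ is empty and $D_i'$ converges smoothly modulo gauge on $S^4$. Thus $[D_\infty]\in\B^\Gamma$ is a Yang-Mills connection on the trivial bundle, and $\E(D_\infty)=c>2$.

If $D$ is smooth and $[D]\in\B^\Gamma$, each element of $\Gamma$ has a unique lift preserving $D$. This makes the bundle of $D$ equivariant. The lifts act on a small ball in the Coulomb slice through $D$, and that ball injects into $\B$. So every class in $\B^\Gamma$ near $[D]$ has a representative that is invariant under the same lifts.

It follows first that $D_\infty\in\mathcal S$. It follows next that
\[
K_*=\{[D]\in K_c^\Gamma: D\in\mathcal S\}
\]
is open and closed in $K_c^\Gamma$. By density of smooth invariant connections, it also follows that $\E\ge c$ on a neighborhood of $K_*$ in $\B^\Gamma$.

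Finally, $b(D_\infty)$ is fixed by $\Gamma$, so it lies on the polar axis. Under polar dilations it moves continuously along that axis, with limits $cP_+$ and $cP_-$. Some dilate of $D_\infty$ therefore has $b=0$, and $K_*\neq\emptyset$.
\end{proof}

\section{Finite dimensional reduction}\label{sec:red}

From now on we assume the hypotheses of Theorem \ref{thm:tech} and write $K=K_c$. The space $\B$ is a metrizable Banach manifold, with charts given by Coulomb slices \cite[Section 4.2]{DK}. Fix a $\Gamma$-invariant distance on it.

Let $\mathcal M_\delta$ be the set of measurable metrics $\gamma$ with the volume form of $g_0$ and $\|\gamma-g_0\|_{L^\infty}\le\delta$. Define
\[
J_\gamma(D)=\E_\gamma(D)+|b(D)|^2 .
\]
Note that $b$ is always computed with $g_0$. We can write $|F|^2_\gamma=\ip{\mathsf C_\gamma F}{F}_{g_0}$, where $\mathsf C_\gamma$ is a bounded field of endomorphisms close to the identity. Since $W^{1,5}\subset C^0$, the differential $dJ_\gamma(D)$ lies in $W^{-1,5}$. It depends smoothly on $D\in W^{1,5}$ and on $\mathsf C_\gamma\in L^\infty$.

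\subsection{Removing the penalty}
Call $\gamma$ \emph{flat} if, in some stereographic chart, it is conformal to a metric with constant coefficients. Such a metric may be discontinuous at the point omitted by the chart. The metric $g_0$ is flat in this sense.

For a vector field $Y$ with flow $\psi_t$, put
\[
\delta_Y\E=\frac d{dt}\Big|_{t=0}\E_{\psi_t^*\gamma}(D).
\]
By conformal invariance, $|\delta_Y\E|\le C\int|L_Y^\circ\gamma|\,d\mu_D$, where $L^\circ$ is the trace-free part of the Lie derivative.

\begin{lem}\label{lem:noether}
There are a neighborhood $\mathcal U_0$ of $K$ and $\delta_0>0$ such that the following holds whenever $[D]\in\mathcal U_0$, $\gamma\in\mathcal M_{\delta_0}$ and $dJ_\gamma(D)=0$.
\begin{enumerate}
\item Suppose that $\gamma$ is smooth, and that $\delta_Y\E=0$ for all $Y$ in some complement of the Killing fields in the space of conformal Killing fields of $g_0$. Then $b(D)=0$, and $D$ is gauge equivalent to a smooth $\gamma$-Yang-Mills connection.
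\item If $\gamma$ is flat, then $b(D)=0$ and $J_\gamma(D)=c$.
\end{enumerate}
In particular, the critical set of $J_{g_0}$ in $\mathcal U_0$ is $K$.
\end{lem}

\begin{proof}
Write $b=b(D)$, $\mu=\mu_D$ and $\beta(x)=\ip bx$. Choose $\mathcal U_0$ so that $|b|$ is small, $\|F_D\|_{L^5}$ is bounded, and
\begin{equation}\label{eq:coerc}
\int|\nabla\beta|^2\,d\mu\ge c_2|b|^2
\end{equation}
for a fixed $c_2>0$. This is possible because $K$ is compact and its members are nonflat.

The equation $dJ_\gamma(D)=0$ reads $D^*\big((\mathsf C_\gamma+2\beta)F_D\big)=0$. In Coulomb gauge relative to a nearby member of $K$, this is an elliptic system. Bootstrapping from $W^{1,5}$ shows that $D$ is smooth wherever $\gamma$ is smooth. Let $Y$ be a smooth vector field compactly supported in that region. Differentiating $J_\gamma((\psi_t^{-1})^*D)$ at $t=0$ gives
\begin{equation}\label{eq:stat}
\Big|\delta_Y\E+2\int Y\beta\,d\mu\Big|\le C|b|\int|L^\circ_Yg_0|\,d\mu .
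\end{equation}

(1) The right side of \eqref{eq:stat} vanishes for conformal Killing fields of $g_0$. So $\int Y\beta\,d\mu=0$ on the given complement. For a Killing field $Y=Rx$ with $R$ skew, $\int Y\beta\,d\mu=\ip b{Rb}=0$ as well. Hence the integral vanishes for the conformal Killing field $Y=\nabla\beta$, and \eqref{eq:coerc} gives $b=0$. The equation is then the Yang-Mills equation of $\gamma$.

(2) In the given chart, $\gamma$ is conformal to the pullback of the Euclidean metric by a linear map $L$ with $|L-\mathrm{Id}|\le C\delta_0$. Let $X=\nabla\beta$ and $Y=L^{-1}X\circ L$. Then $L_Y^\circ\gamma=0$. The difference $Y-X$ is a polynomial vector field of degree at most two, with coefficients bounded by $C\delta_0|b|$. If $r$ is the $g_0$-distance to the omitted point, it follows that
\[
|Y-X|_{g_0}\le C\delta_0|b|,\qquad|L_Y^\circ g_0|\le C\delta_0|b|\,r^{-1}.
\]
H\"older's inequality gives $\int r^{-1}d\mu\le C$ and $\mu(r<2s)\le Cs^{12/5}$. Apply \eqref{eq:stat} to $Y$ cut off on $\{s<r<2s\}$. The terms containing the derivative of the cutoff are $O(s^{7/5})$. Letting $s\to0$ and using \eqref{eq:coerc}, we get
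\[
c_2|b|^2\le C\delta_0|b|^2 .
\]
So $b=0$ if $\delta_0$ is small.

Thus $L_*D$ is a Yang-Mills connection of finite energy on Euclidean $\R^4$. It extends to the round sphere, on a bundle with the same $p_1$ as $E$. Its energy $\E_\gamma(D)$ is therefore a critical value of $\E$ on $E$. This value is close to $c$ when $\mathcal U_0$ and $\delta_0$ are small, so it equals $c$.
\end{proof}

\subsection{Equivariant coordinates}
The set $K$ need not be a manifold, and the nullity of the Hessian may vary along it. We therefore use an auxiliary map to a Euclidean space in place of a kernel bundle.

\begin{lem}\label{lem:pi}
There are $\Lambda>0$, an orthogonal representation $\R^m$ of $\Gamma$, and a smooth equivariant map $\pi$ from a neighborhood of $K$ in $\B$ to $\R^m$, with the following properties.
\begin{enumerate}
\item In Coulomb charts, $d\pi$ is a smooth map with values in $L^5$.
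\item For $[D]\in K$ and every nonzero $a\in W^{1,2}$ with $D^*a=0$,
\[
d^2J_{g_0}(a,a)+2\Lambda|d\pi(a)|^2>0 .
\]
\item $\pi$ is injective on $K$.
\end{enumerate}
\end{lem}

\begin{proof}
For $[D_0]\in K$, let $u$ be the Coulomb chart at $D_0$, so that $D$ is gauge equivalent to $D_0+u(D)$ with $D_0^*u=0$. Up to the gauge transformation involved, its differential is
\[
a\mapsto a-(D_0+u)\big(D_0^*(D_0+u)\big)^{-1}D_0^*a .
\]
On a small chart this operator is bounded on $L^{5/4}$ and on $L^2$, and it depends smoothly on $D$. Let $\{\omega_j\}$ be smooth forms with dense span in $L^2$. Then the functions $\ip u{\omega_j}_{L^2}$ and $\|u\|_{L^2}^2$ satisfy (1).

Take a neighborhood $\mathcal V$ of $[D_0]$ whose closure lies in the chart. On the compact set $K\cap\partial\mathcal V$, the norm $\|u\|_{L^2}$ has a positive lower bound. Hence a suitable cutoff $\chi=\theta(\|u\|_{L^2}^2)$, equal to $1$ near $[D_0]$ and extended by zero outside $\mathcal V$, is smooth on a neighborhood of $K$. Cover $K$ by the interiors of finitely many sets $\{\chi=1\}$. List all the corresponding functions $\chi$ and $\chi\ip u{\omega_j}$ as $W_1,W_2,\dots$. They satisfy (1) and separate the points of $K$. At each $[D]\in K$, their differentials have no common zero $a\ne0$ with $D^*a=0$.

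We claim that (2) holds for $\pi=(W_1,\dots,W_k)$ and $\Lambda=k$ when $k$ is large. Otherwise there are $[D_k]\in K$ and $a_k$ violating it, with $\|a_k\|_{W^{1,2}}=1$. We may assume that $D_k\to D$ smoothly and $a_k\to a$ weakly. The G\aa rding inequality
\[
d^2J_{g_0}(a_k,a_k)\ge C^{-1}\|a_k\|_{W^{1,2}}^2-C\|a_k\|_{L^2}^2
\]
gives $a\neq0$. It also gives $dW_j(a)=0$ for every $j$, a contradiction.

Now consider, as a function of $D$,
\begin{equation}\label{eq:G}
G(D,y,\gamma)=J_\gamma(D)+\Lambda|\pi(D)-y|^2 .
\end{equation}
Each $[D]\in K$ is a critical point of $G(\cdot,\pi(D),g_0)$, with the form in (2) as its Hessian. Regard this Hessian as an operator from the $W^{1,5}$ slice to the dual of the $W^{1,5/4}$ slice. It differs from the Yang-Mills Jacobi operator by an operator of finite rank, so it is Fredholm of index zero. By (2) it is invertible. The uniqueness statement of the implicit function theorem shows that $\pi|_K$ is locally injective.

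By compactness of $K$, adding finitely many further $W_j$ makes $\pi|_K$ injective. Finally, add all the $\Gamma$-translates of the components, so that $\Gamma$ permutes the coordinates. Adding components preserves (1), (2) and (3).
\end{proof}

\subsection{The reduced function}
With $\pi$ as in Lemma \ref{lem:pi}, define $G$ by \eqref{eq:G}.

\begin{lem}\label{lem:red}
There are $r>0$, $\delta_1>0$ and an invariant open neighborhood $U$ of $\pi(K)$ with the following property. For $y\in U$ and $\gamma\in\mathcal M_{\delta_1}$, the function $G(\cdot,y,\gamma)$ has exactly one critical point $D(y,\gamma)\in\mathcal U_0$ with
\[
\operatorname{dist}(D,K)<r,\qquad|\pi(D)-y|<r .
\]
It depends smoothly on $y$ and on $\mathsf C_\gamma\in L^\infty$. Moreover, if $y_i\to y$ in $U$ and $\gamma_i\to\gamma$ in measure within $\mathcal M_{\delta_1}$, then $D(y_i,\gamma_i)\to D(y,\gamma)$ in $\B$.
\end{lem}

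\begin{proof}
As in the previous proof, the Hessian is invertible at each point $(D_0,\pi(D_0),g_0)$ with $[D_0]\in K$. The implicit function theorem gives existence, uniqueness and smoothness near each such point. Finitely many of these neighborhoods suffice.

Suppose that the asserted uniqueness failed along a sequence with $r\to0$, $\delta_1\to0$ and $U$ shrinking to $\pi(K)$. The two sequences of solutions would subconverge to points of $K$ with the same image under $\pi$. These points coincide by Lemma \ref{lem:pi}(3), contradicting local uniqueness. Having fixed $r$, we shrink $U$ and $\delta_1$ to obtain existence.

The contraction estimate in the implicit function theorem is uniform for $\gamma\in\mathcal M_{\delta_1}$. For $D=D(y,\gamma)$ it gives, in a chart,
\[
\|D(y_i,\gamma_i)-D\|_{W^{1,5}}\le C\big(|y_i-y|+\|(\mathsf C_{\gamma_i}-\mathsf C_\gamma)F_D\|_{L^5}\big).
\]
The right side tends to zero by dominated convergence.
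\end{proof}

Set $f_\gamma(y)=G(D(y,\gamma),y,\gamma)$ and $f=f_{g_0}$. Then
\begin{equation}\label{eq:grad}
\nabla f_\gamma(y)=2\Lambda\big(y-\pi(D(y,\gamma))\big).
\end{equation}
So at a critical point $y$ of $f_\gamma$, the connection $D(y,\gamma)$ is a critical point of $J_\gamma$, and $f_\gamma(y)=J_\gamma(D(y,\gamma))$. By Lemma \ref{lem:noether}, the critical set of $f$ is exactly $\pi(K)$, and $f=c$ on it. By uniqueness, $y\mapsto D(y,g_0)$ is equivariant and $f$ is invariant. As $\delta\to0$, we have $f_\gamma\to f$ in $C^1$ on compact subsets of $U$, uniformly for $\gamma\in\mathcal M_\delta$.

\section{Proof of the main theorem}\label{sec:proof}

\subsection{An isolating block with nonzero cohomology}
The sets $K_*$ and $K^\Gamma\setminus K_*$ are compact and disjoint. Choose disjoint neighborhoods of them in $\B^\Gamma$, with $\E\ge c$ on the first. Shrink $U$ so that $D(y,g_0)$ lies in one of the two for every $y\in U^\Gamma$. Let $U_*$ be the set of $y\in U^\Gamma$ for which it lies in the first. Then $U_*$ is open and closed in $U^\Gamma$, it contains $\pi(K_*)$, and
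\begin{equation}\label{eq:locmin}
f\ge c\ \text{ on }U_*,\quad\text{with equality only on }\pi(K).
\end{equation}
Indeed, equality forces $\pi(D(y,g_0))=y$, and then $\nabla f(y)=0$ by \eqref{eq:grad}.

Choose a smooth invariant function $\rho:U\to[0,1]$ that vanishes near $\pi(K)$ and equals $1$ outside a compact subset of $U$. Choose $\eta>0$ so that $4\eta|\nabla\rho|\le|\nabla f|$ on $U$. Put
\[
h_\pm=\pm(f-c)-\eta(1-2\rho),\qquad N=\{h_+\le0,\ h_-\le0\},\qquad N^\pm=N\cap\{h_\pm=0\}.
\]
These sets are invariant. They are compact, since $\rho\le\frac12$ on $N$. On $\pi(K)$ we have $h_\pm=-\eta$, so
\begin{equation}\label{eq:transv}
\pm\ip{\nabla h_\pm}{\nabla f}\ge\tfrac12|\nabla f|^2>0\quad\text{on }N^\pm .
\end{equation}

\begin{lem}\label{lem:nonzero}
$H^*(N,N^-)\neq0$.
\end{lem}

\begin{proof}
The set $N\cap U_*$ is nonempty, and it is open and closed in $N^\Gamma$. It does not meet $N^-$. Indeed, $f\le c$ on $N^-$, so by \eqref{eq:locmin} a common point would lie in $\pi(K)$, where $h_-=-\eta$. Hence $H^0(N^\Gamma,(N^-)^\Gamma)\ne0$, and \eqref{eq:smith} gives the result.
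\end{proof}

\subsection{A critical point in the interior}
Let $B$ be the open unit ball of $\R^5$.

\begin{lem}\label{lem:LS}
Let $\Phi(q,y)$ be a function on $\bar B\times U$ such that $\Phi$ and $\nabla_y\Phi$ are continuous, and $\Phi$ is $C^1$ on $B\times U$. Suppose that
\begin{enumerate}
\item $\pm\ip{\nabla h_\pm}{\nabla_y\Phi}>0$ on $\bar B\times N^\pm$;
\item $\Phi=c$ on the set $Z=\{(q,y)\in\partial B\times N:\nabla_y\Phi=0\}$.
\end{enumerate}
Then $\Phi$ has a critical point in $B\times N$.
\end{lem}

\begin{proof}
Suppose not, and put $X=\bar B\times N$ and $X^-=\bar B\times N^-$.

\emph{A descending flow.} To each $x\in X\setminus Z$ we assign a constant vector, and a small ball about $x$ whose closure misses $Z$.
\begin{itemize}
\item If $\nabla_y\Phi(x)\ne0$, take the vector $(0,-\nabla_y\Phi(x))$. Choose the ball so that on its intersection with $X$ the vector strictly decreases $\Phi$, strictly decreases $h_+$ along $\bar B\times N^+$, and strictly increases $h_-$ along $X^-$. This is possible by (1).
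\item Otherwise $x$ lies in $B\times\{h_+<0,h_-<0\}$ and $\nabla_q\Phi(x)\neq0$. Take the vector $(-\nabla_q\Phi(x),0)$, and a ball inside that open set on which the vector strictly decreases $\Phi$.
\end{itemize}
Countably many of these balls cover $X\setminus Z$. Multiply each vector by a bump function that is positive exactly on its ball, and add them with rapidly decreasing positive coefficients. The result is a smooth vector field.

This field vanishes on $Z$, and its $q$-component vanishes on $\partial B\times N$. So its flow preserves both $q\in B$ and $q\in\partial B$. The function $\Phi$ strictly decreases along the orbits in $X\setminus Z$. An orbit leaves $X$ exactly when it reaches $X^-$, which it crosses transversally. Stopping the orbits on $X^-$ therefore gives a continuous semiflow $\varphi_t$ on $X$, which preserves $X^-$ and $\partial B\times N$.

\emph{Long orbits.} If an orbit of the vector field stays in $X$ for all $t\in\R$, then its limit points in both directions lie in $Z$. By (2), $\Phi$ is constant along it, so the orbit is a point of $Z$. By compactness there is $T>0$ such that every orbit segment of duration $2T$ in $X$ has its midpoint in $\{|q|>1/2\}$. Thus $X=X_1\cup X_2$, where
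\[
X_1=\varphi_{2T}^{-1}(X^-),\qquad X_2=\varphi_T^{-1}\big(\{|q|\ge1/2\}\big).
\]

\emph{The cup product.} By Lemma \ref{lem:nonzero} there is a nonzero class $u\in H^k(X,X^-)$ pulled back from $(N,N^-)$. Let $v\in H^5(X,\partial B\times N)$ be the pullback of the generator of $H^5(\bar B,\partial B)$. By the K\"unneth formula,
\[
u\cup v\ne0\quad\text{in }H^{k+5}\big(X,X^-\cup(\partial B\times N)\big).
\]
On the other hand, $u=\varphi_{2T}^*u$ comes from $H^k(X,X_1)$. The class $v$ comes from $H^5(X,\{|q|\ge1/2\})$, so $v=\varphi_T^*v$ comes from $H^5(X,X_2)$. Hence $u\cup v$ comes from $H^{k+5}(X,X_1\cup X_2)=0$. This is a contradiction.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:tech}]
For $q\in B$ let
\[
\psi_q(x)=q+\frac{1-|q|^2}{|x+q|^2}(x+q),\qquad x\in S^4 .
\]
This conformal map is the boundary value of the hyperbolic translation taking $0$ to $q$. Let $\gamma_q$ be the metric conformal to $\psi_q^*g$ that has the volume form of $g_0$. It is smooth and depends smoothly on $q\in B$. Since $\psi_q$ is conformal for $g_0$, we have $\gamma_q\in\mathcal M_{\delta(g)}$.

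For $q\in\partial B$, use the stereographic chart centered at $q$, and let $\gamma_q\in\mathcal M_{\delta(g)}$ be conformal to the constant metric $g(q)$ in that chart. This metric is flat in the sense of Section \ref{sec:red}. For $q\in B\setminus\{0\}$, the map $\psi_q$ is a dilation in the chart centered at $q/|q|$, by a factor that tends to zero as $|q|\to1$. Since $g$ is continuous, $q\mapsto\gamma_q$ is continuous in measure on all of $\bar B$.

Assume $\delta(g)\le\min(\delta_0,\delta_1)$, and set
\[
\Phi(q,y)=f_{\gamma_q}(y).
\]
By Lemma \ref{lem:red} and \eqref{eq:grad}, $\Phi$ has the regularity required in Lemma \ref{lem:LS}. Condition (1) follows from \eqref{eq:transv} when $\delta(g)$ is small. Condition (2) is Lemma \ref{lem:noether}(2). So $\Phi$ has a critical point $(q,y)\in B\times N$.

Put $D=D(y,\gamma_q)$. Since $\nabla_y\Phi=0$, we have $dJ_{\gamma_q}(D)=0$. For $\dot q\in\R^5$, let $Y$ be the initial velocity of the path of conformal maps $\psi_q^{-1}\circ\psi_{q+t\dot q}$. As $D$ is a critical point of $G$, its own variation does not contribute to the derivative of $\Phi$ in $q$. Hence
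\[
\delta_Y\E=\ip{\nabla_q\Phi}{\dot q}=0 .
\]
Extended to the ball, these fields $Y$ move the origin in every direction. So they span a complement of the Killing fields. By Lemma \ref{lem:noether}(1), $D$ is a smooth Yang-Mills connection for $\gamma_q$, after a gauge transformation. Therefore $(\psi_q^{-1})^*D$ is a smooth Yang-Mills connection for $g$.

Its stabilizer is trivial, and its holonomy group is connected because $S^4$ is simply connected. So the holonomy group is $SO(3)$. Its energy is $\Phi(q,y)$. Since $|f-c|\le\eta$ on $N$, this is within $\varepsilon$ of $c$ if we choose $\eta<\varepsilon/2$ and then $\delta(g)$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\Gamma$, $c$ and $K_*$ from Theorem \ref{thm:min}. The value $c$ is isolated by (Y3), and $K_c$ is compact by Lemma \ref{lem:compact}. Now apply Theorem \ref{thm:tech}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pinch}]
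Consider a sequence of such manifolds with $\kappa\to1$. By Klingenberg's injectivity radius estimate and Cheeger--Gromov compactness, a subsequence converges in $C^{1,\alpha}$, after diffeomorphisms, to the round sphere. Theorem \ref{thm:main} applies to all but finitely many members of this subsequence. So there is no sequence of counterexamples with $\kappa\to1$.
\end{proof}

\begin{thebibliography}{WWW}
\bibitem[AHS]{AHS} M. Atiyah, N. Hitchin and I. Singer, Self-duality in four-dimensional Riemannian geometry, Proc. Roy. Soc. London A 362 (1978).
\bibitem[AM]{AM} A. Ambrosetti and A. Malchiodi, A multiplicity result for the Yamabe problem on $S^n$, J. Funct. Anal. 168 (1999).
\bibitem[Bor]{Bor} G. Bor, Yang-Mills fields which are not self-dual, Comm. Math. Phys. 145 (1992).
\bibitem[Bre]{Bre} G. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.
\bibitem[CG]{CG} E. \c Cineli and V. Ginzburg, On the iterated Hamiltonian Floer homology, Commun. Contemp. Math. 23 (2021).
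\bibitem[Con]{Con} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS 38, Amer. Math. Soc., 1978.
\bibitem[DK]{DK} S. Donaldson and P. Kronheimer, \emph{The geometry of four-manifolds}, Oxford Univ. Press, 1990.
\bibitem[GKS]{GKS} M. Gursky, C. Kelleher and J. Streets, A conformally invariant gap theorem in Yang-Mills theory, Comm. Math. Phys. 361 (2018).
\bibitem[GM]{GM} D. Gromoll and W. Meyer, On differentiable functions with isolated critical points, Topology 8 (1969).
\bibitem[Gri]{Gri} U. Gritsch, Morse theory for the Yang-Mills functional via equivariant homotopy theory, Trans. Amer. Math. Soc. 352 (2000).
\bibitem[Her]{Her} J. Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, C. R. Acad. Sci. Paris 270 (1970).
\bibitem[HTY]{HTY} M.-C. Hong, G. Tian and H. Yin, The Yang-Mills $\alpha$-flow in vector bundles over four manifolds and its applications, Comment. Math. Helv. 90 (2015).
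\bibitem[Par]{Par} T. Parker, Non-minimal Yang-Mills fields and dynamics, Invent. Math. 107 (1992).
\bibitem[Sch]{Sch} A. Schlatter, Long-time behaviour of the Yang-Mills flow in four dimensions, Ann. Global Anal. Geom. 15 (1997).
\bibitem[Sed]{Sed} S. Sedlacek, A direct method for minimizing the Yang-Mills functional over 4-manifolds, Comm. Math. Phys. 86 (1982).
\bibitem[SS]{SS} L. Sadun and J. Segert, Non-self-dual Yang-Mills connections with nonzero Chern number, Bull. Amer. Math. Soc. 24 (1991).
\bibitem[SSU]{SSU} L. Sibner, R. Sibner and K. Uhlenbeck, Solutions to Yang-Mills equations that are not self-dual, Proc. Nat. Acad. Sci. USA 86 (1989).
\bibitem[Str]{Str} M. Struwe, The Yang-Mills flow in four dimensions, Calc. Var. Partial Differential Equations 2 (1994).
\bibitem[Tau]{Tau} C. Taubes, A framework for Morse theory for the Yang-Mills functional, Invent. Math. 94 (1988).
\bibitem[Uhl]{Uhl} K. Uhlenbeck, Removable singularities in Yang-Mills fields, Comm. Math. Phys. 83 (1982).
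\bibitem[Wal]{Wal} A. Waldron, Long-time existence for Yang-Mills flow, Invent. Math. 217 (2019).
\bibitem[Wan]{Wang} H.-Y. Wang, The existence of nonminimal solutions to the Yang-Mills equation with group $SU(2)$ on $S^2\times S^2$ and $S^1\times S^3$, J. Differential Geom. 34 (1991).
\bibitem[Wit]{Wit} E. Witten, Some exact multipseudoparticle solutions of classical Yang-Mills theory, Phys. Rev. Lett. 38 (1977).
\bibitem[WY]{WY} A. Waldron and H. Yin, The Yang-Mills equation near instanton-anti-instanton configurations, arXiv:2604.15200.
\bibitem[Yin]{Yin} H. Yin, Direct minimizing method for Yang-Mills energy over $SO(3)$ bundle, arXiv preprint, 2021.
\end{thebibliography}

\end{document}
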